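\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Ss}{\mathbf{S}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Flows with Infinitely Many Singular Times]{Mean Curvature Flows with Unbounded Topology and Infinitely Many Singular Times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a mean curvature flow in $\RR^4$ that starts from a smooth, closed, embedded hypersurface, is smooth at almost every time, and has only multiplicity-one tangent flows, but has infinitely many singular times and unbounded first Betti number. The first singular set is a circle, and different closed subsets of that circle give different continuations. We also prove that innermost and outermost flows in $\RR^4$ of entropy less than two are smooth at almost every time.
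\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question about mean curvature flow through singularities is the following:

\begin{quote}{\bf Finiteness Question}. \it Let $M(t)$ be a mean curvature flow in $\RR^{n+1}$ that starts from a smooth, closed, embedded hypersurface and is smooth at almost every time. Must the number of singular times be finite? Must the topology of $M(t)$ at least stay bounded?
\end{quote}

(Smoothness at almost every time is assumed because singularities can persist when the flow is not unique. See \cite{DH} and the introduction of \cite{DHS}.)

For surfaces, Ilmanen's genus-reduction conjecture \cite{Ilm95} offered a reason for finiteness: each singularity other than a neckpinch or a shrinking sphere would use up some genus. The conjecture holds for innermost and outermost flows \cite{BK,CCS}. Hoffman, Mart\'in, and White \cite{HMW} disproved it in general, and Chen \cite{Chen} then gave counterexamples that start from closed surfaces. In those examples, the genus after the singularity can be made as large as one wishes by changing the flow. However, each individual flow has a single singular point and bounded genus. Thus the examples leave the Finiteness Question open.

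In this paper, we show that in $\RR^4$ the answer to both parts of the question is no.

We call a Brakke flow {\bf standard} if it is integral, unit-regular, and cyclic mod~$2$. A spacetime point of such a flow is {\bf regular} if its Gauss density is $1$, in which case the flow is smooth near it, and {\bf singular} if its density is greater than~$1$. A time is {\bf regular} if there are no singular points at that time.

\begin{theorem}\label{intro-theorem}
There is a standard Brakke flow $t\in[-T,\tau]\mapsto M(t)$ in $\RR^4$, where $T,\tau>0$, with the following properties:
\begin{enumerate}
\item For $t<0$, the flow is a smooth flow of closed, connected, embedded hypersurfaces. At time $0$, the singular set is a round circle.
\item Every Gauss density is less than $2$. In particular, every tangent flow has multiplicity one.
\item Almost every time is regular.
\item There is a $c>0$ such that, for all sufficiently small regular times $t>0$,
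\[
  b_1(M(t))\ \ge\ \frac{c}{t^{1/2}\,|\log t|^{2}}.
\]
\end{enumerate}
Consequently, the flow has infinitely many singular times, its singular set has infinitely many connected components, and its smooth time slices have infinitely many diffeomorphism types.
\end{theorem}

Here $b_1$ is the first Betti number. In fact, we get uncountably many such flows from one initial hypersurface. Each of them makes a choice only at time $0$: afterwards, it is the innermost evolution of its own time slices. See Theorem~\ref{main-theorem}.

The third assertion comes from a general regularity theorem.

\begin{theorem}\label{regularity-theorem}
Let $\Mm$ be a compactly supported standard Brakke flow in $\RR^4$, defined on an open time interval. Suppose that $\Mm$ is a limit of standard Brakke flows $\Mm_i$ whose supports are disjoint from the support of $\Mm$. Then, for almost every $t$, the flow $\Mm$ has no singular point of density less than $2$ at time $t$.
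\end{theorem}

The innermost and outermost flows from a closed hypersurface are such limits \cite{HW20}. Thus, in $\RR^4$, they are smooth at almost every time whenever the initial entropy is less than $2$. Chodosh, Mantoulidis, and Schulze \cite{CMS} proved a stronger conclusion for \emph{generic} initial hypersurfaces in that entropy range. Theorem~\ref{regularity-theorem} requires no genericity.

We do not answer the Finiteness Question in $\RR^3$, nor for flows that are uniquely determined by their initial data. Our examples depend on non-uniqueness, as do those of \cite{HMW} and \cite{Chen}. They also depend on the fourth dimension, for a reason we now explain.

Consider a very flat double cone in $\RR^3$, and think of it as bounding a thin slab whose thickness vanishes at the vertex. The cone can evolve in two quite different ways \cite{ACI}. Its two sheets can separate, or a hole can open in the slab. Ilmanen and White \cite{IW} and Ketover \cite{Ket} found shrinkers asymptotic to such cones. In $\RR^4$, a closed hypersurface can develop a whole circle $\Gamma$ of these singularities at one instant. Given a closed set $K\subset\Gamma$, we open holes at the points of $K$ and separate the sheets everywhere else.

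The holes grow and merge. However, we show that a gap of length $\ell$ in $K$ keeps the holes on its two sides apart for a time comparable to $\ell^2$. Each surviving gap contributes a handle, so if $K$ has infinitely many gaps, then the number of handles tends to infinity as $t\downarrow0$. The proof uses only barriers and induction on scales. In particular, no parameters have to be tuned after time~$0$.

The main difficulty in Theorem~\ref{regularity-theorem} is that $\RR^4$ contains singular minimal cones of density less than $2$, and a Brakke flow can rest at such a cone for an interval of time. These cones are unstable. We show that a flow resting at one would repel all disjoint flows by a definite amount. A covering argument reduces the theorem to that case, together with the case of cylindrical singularities.

\bigskip

Finiteness has been studied from several directions. Ilmanen and Colding, Minicozzi, and Pedersen conjectured that the singularities of a generic flow are isolated; see \cite{CMP}. Daniels-Holgate, Hershkovits, and Sz\'ekelyhidi \cite{DHS} recently proved this in $\RR^3$ and for mean convex flows. Miura \cite{Miu} constructed a flow with infinitely many singular times, but its initial hypersurface is already singular. In dimensions above three, Betti numbers can increase by a finite amount even in a mean convex flow; see Diederen \cite{Die}. Thus in $\RR^4$ the issue is boundedness of the topology, not monotonicity.

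Several of our tools come from earlier work. Closed flows with the singularities we need were constructed by Chen, Lee, Sun, and Zhao \cite{CLSZ}, building on \cite{LZ}. The use of nearby disjoint flows to constrain singularities is central to \cite{CCMS} and \cite{CMS}. Our treatment of cylindrical points follows Colding and Minicozzi \cite{CM16}, the covering argument refines White's stratification \cite{Whi97}, and the blow-up mechanism in Lemma~\ref{subsolution-lemma} is that of Baras and Goldstein \cite{BG}.

\bigskip

Section~\ref{preliminaries-section} lists the results that we quote, and Section~\ref{thin-section} shows that holes in thin flows expand. The main theorem is stated in Section~\ref{main-section}. Section~\ref{barrier-section} contains the barrier estimates, and Section~\ref{construction-section} constructs the flows. Theorem~\ref{regularity-theorem} is proved in Sections~\ref{cones-section} and~\ref{regular-section}. In Section~\ref{counting-section}, we count handles and deduce Theorem~\ref{intro-theorem}. The appendix constructs the flow up to its first singular time.

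\section{Preliminaries}\label{preliminaries-section}

We write points of $\RR^3$ as $(x,z)$ and points of $\RR^4$ as $(x,z,y)$, where $x\in\RR^2$. If $\Mm$ is a Brakke flow, then $M(t)$ is the time-$t$ slice of its spacetime support, and $\Theta(X)$ is its Gauss density at $X$. We let
\[
 P((p,t),r)=\{(p',t'): |p'-p|\le r,\ |t'-t|\le r^2\}.
\]
A {\bf weak set flow} is a closed subset of spacetime that avoids every smooth, compact mean curvature flow from which it is disjoint at some time. The largest weak set flow starting from a closed set is its {\bf level set flow}. We use the following facts.

\begin{enumerate}
\renewcommand{\labelenumi}{(F\arabic{enumi})}
\item A sequence of standard flows with bounded area has a subsequence converging to a standard flow. After the initial time, the supports converge, $\Theta$ is upper semicontinuous, and the convergence is smooth near regular points of the limit \cite{Ilm94,Whi05,Whi09}.

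\item The support of an integral Brakke flow is a weak set flow \cite{Ilm94}. A Kuratowski limit of weak set flows is a weak set flow, and its initial slice lies in the limit of the initial slices. If two weak set flows, compact or not, are a positive distance apart at some time, then their distance is nondecreasing from then on \cite{Whi24}.

\item A weak set flow cannot first touch a smoothly moving closed region at an interior point. Nor can it do so at a boundary point where the outward normal velocity is strictly less than the outward component of the mean curvature vector \cite{HW23}.

\item If $D$ is a smooth, compact region, then there is a standard Brakke flow starting from $\partial D$ whose support is the spacetime boundary of the level set flow of $D$ \cite[Appendix~B]{HW20}.

\item An entire Lipschitz graph evolves smoothly for all time \cite{EH}. The closed regions above it, below it, and between two ordered such graphs are weak set flows.

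\item Let $\Nn$ be a tangent flow at $X$. Its {\bf spine} is the set of points at which $\Nn$ has density at least $\Theta(X)$. The spine has the form $E\times\{0\}$, $E\times(-\infty,a]$ with $a\ge0$, or $E\times\RR$. Here $E$ is a linear subspace along which $\Nn$ is translation invariant for $t<0$. In the last two cases, $\Nn$ is a fixed stationary cone for $t<0$. In the last case, it is that cone for all $t$, and we call it {\bf static} \cite[Section~8]{Whi97}.

\item If one tangent flow at $X$ is a multiplicity-one shrinking cylinder, then it is the only tangent flow at $X$ \cite{CM15}.
\end{enumerate}

We also need the following shrinkers.

\begin{theorem}[Ketover {\cite[Theorem~1.1]{Ket}}]\label{shrinker-theorem}
For every $\eps>0$, there is a connected, properly embedded shrinker $S\subset\RR^3$ of entropy less than $2$ that is smoothly asymptotic, with multiplicity one, to the boundary $C$ of an open cone $W$ such that
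\[
   \{z=0\}\setminus\{0\}\ \subset\ W\ \subset\ \{|z|\le\eps|x|\}.
\]
\end{theorem}

(For large genus, Ketover's shrinker has two graphical conical ends that are mirror images in $\{z=0\}$, and their links converge to the equator. The links are disjoint because the entropy is less than $2$. The cone $W$ is the region between them.)

\section{Thin Flows}\label{thin-section}

We say that a weak set flow $Z$ in $\RR^4$ is {\bf $\eps$-thin} if, at each time $s$ in its domain,
\[
   Z(s)\subset\{|z|\le\eps\,(|x|^2+4s)^{1/2}\}.
\]

\begin{lemma}\label{thin-lemma}
If this inclusion holds at one time $a\ge0$, then it holds at all later times.
\end{lemma}

\begin{proof}
The function $w=\eps(|x|^2+4s)^{1/2}$ is convex in $x$ and satisfies $w_s\ge\Delta w$. Hence it is a supersolution of graphical mean curvature flow. For $\delta>0$, the graphical flow starting from $w(\cdot,a)+\delta$ therefore stays below $w+\delta$. By (F2) and (F5), $Z$ stays below that flow. Now let $\delta\to0$, and argue in the same way from below.
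\end{proof}

\begin{lemma}\label{expanding-lemma}
There is an $\eps\in(0,\frac1{10})$ with the following property. If $Z$ is an $\eps$-thin weak set flow on $[1,4]$, and if $Z(1)$ is disjoint from $B(0,1)$, then $Z(s)$ is disjoint from $\overline{B(0,3)}$ for $2\le s\le4$.
\end{lemma}

\begin{proof}
Suppose not. Letting $\eps\to0$, we get a weak set flow $Z$ contained in $\{z=0\}$ such that $Z(1)$ is disjoint from $B(0,1)$, and such that $Z(s)$ contains a point $q$ for some $s\in[2,4]$.

Let $g$ be a graphical flow $z=g(x,y,\cdot)$ whose value at time $1$ is smooth, nonnegative, not identically zero, and supported in $\{|(x,y)|\le\frac12\}$. By the strong maximum principle, $g>0$ after time $1$. For each $\delta>0$, the region $\{z\le g-\delta\}$ is a positive distance from $Z$ at time $1$, so it remains disjoint from $Z$. But for small $\delta$, it contains $q$ at time $s$.
\end{proof}

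For the rest of the paper, we fix this $\eps$, together with the corresponding $S$, $C$, and $W$ from Theorem~\ref{shrinker-theorem}.

\section{The Main Theorem}\label{main-section}

For $R>0$, $z>-R$, and $y\in\RR/2\pi R\ZZ$, let
\[
  \Phi(x,z,y)=\bigl(x,\ (R+z)\cos(y/R),\ (R+z)\sin(y/R)\bigr).
\]
Let $\Gamma$ be the circle $\Phi(\{x=0,\,z=0\})$. We identify $\Phi(0,0,y)$ with $y$, which is arclength along $\Gamma$. Whenever we blow up at points of $\Gamma$, we also rotate so that $\Phi$ converges to the identity map of $\RR^4$.

\begin{proposition}\label{edge-proposition}
For some $R$ and $T>0$, there is a smooth mean curvature flow $t\in[-T,0)\mapsto M(t)$ of closed, connected, embedded hypersurfaces in $\RR^4$, and there is a bounded open set $\Omega=\Phi(\Omega'\times\RR/2\pi R\ZZ)$, such that:
\begin{enumerate}
\item $\partial\Omega\setminus\Gamma$ is a smooth, embedded hypersurface, and $M(t)$ converges to it smoothly in $\RR^4\setminus\Gamma$ as $t\uparrow0$.
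\item At each point of $\Gamma\times\{0\}$, the tangent flow is $|t|^{1/2}S\times\RR$ for $t<0$.
\item As $r\to0$, the sets $r^{-1}\Omega'$ converge to $W$, and their boundaries converge to $C$ smoothly away from the origin.
\end{enumerate}
\end{proposition}

Flows with these tangent flows are constructed in \cite{CLSZ}. Since we also need the slice at time $0$, we give a proof in the appendix.

\begin{theorem}\label{main-theorem}
There are constants $\Lambda,\tau>0$ with the following property. For each nonempty closed set $K\subset\Gamma$, the flow in Proposition~\ref{edge-proposition} extends to a standard Brakke flow on $[-T,\tau]$ such that:
\begin{enumerate}
\item\label{density-item} The singular set at time $0$ is $\Gamma$, no area is lost at time $0$, and $\Theta<2$ everywhere.
\item\label{inner-item} For $t>0$, the support is the boundary of an open subset $\Uu$ of spacetime. If $0<t<t'$, then the slice $U(t')$ of $\Uu$ is the union of the level set flows, for time $t'-t$, of the compact subsets of $U(t)$.
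\item\label{regular-item} Almost every time is regular.
\item\label{betti-item} If $t>0$ is a regular time, then
\[
   b_1(M(t))\ge n_K(t)-1,
\]
where $n_K(t)$ is the number of components of $\Gamma\setminus K$ of length at least $2\Lambda\sqrt t$.
\end{enumerate}
Different sets $K$ give different flows.
\end{theorem}

Assertions~\eqref{density-item} and~\eqref{inner-item} are proved in Section~\ref{construction-section}. The rest is proved in Section~\ref{counting-section}.

\section{Walls and Holes}\label{barrier-section}

Fix $L$ so large that $B((x,0),10)\subset W$ whenever $|x|\ge L$. The constants in this section do not depend on $K$.

\begin{definition}
For $t>0$, a {\bf wall} is a disk
\[
  \Phi(\{(x,0,y):|x|\le L\sqrt t\}),\qquad\text{where }\dist(y,K)\ge\Lambda\sqrt t .
\]
Let $V(t)$ be the union of all the walls and the set $\{p\in\Omega:\dist(p,\partial\Omega)\ge8\sqrt t\}$. Let
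\[
 Y(t)=\Phi\bigl(\{x=0,\ |z|=\tfrac12\sqrt t\}\ \cup\ \{x=0,\ |z|\le\tfrac12\sqrt t,\ y\in K\}\bigr).
\]
\end{definition}

Thus $Y(t)$ is a ladder. It consists of a circle above the slab, a circle below the slab, and a rung through each point of $K$. Our flows will separate $V(t)$ from $Y(t)$.

\begin{lemma}[Wall Lemma]\label{wall-lemma}
There exist $\kappa\in(0,\eps]$, $\Lambda\ge8$, and $t_0>0$ with the following property. If $0<t\le t_0$, and if $N$ is a weak set flow on $[t,16t]$ such that $\dist(N(t),V(t))\ge\kappa\sqrt t$, then
\[
   \dist(N(s),V(s))\ge3\kappa\sqrt s\qquad\text{for }4t\le s\le16t.
\]
\end{lemma}

\begin{proof}
First suppose that $p\in\Omega$ and $\dist(p,\partial\Omega)\ge8\sqrt s$. Then $\overline{B(p,4\sqrt s)}\subset V(t)$. Comparison with a shrinking ball gives
\[
  \dist(p,N(s))^2\ge16s-6(s-t)\ge10s.
\]
Thus it remains to treat the walls.

Let $f(x,s)$ be a graphical flow whose value at time $1$ is a smooth function, with values in $[0,1]$, that vanishes for $|x|\le L$ and equals $1$ for $|x|\ge L+1$. By the strong maximum principle,
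\[
  c:=\min\{f(x,s):|x|\le4L+1,\ 4\le s\le16\}>0 .
\]
Let $\kappa=\min\{\eps,c/20\}$.

Suppose that, for every large $j$, the lemma fails with $\Lambda=j$ and $t_0=1/j$. Then we have $K_j$, $t_j$, $s_j$, and $N_j$ such that $N_j(s_j)$ comes within $3\kappa\sqrt{s_j}$ of a wall of $V(s_j)$. Let $y_j$ be the center of that wall. Since $\dist(y_j,K_j)\ge2j\sqrt{t_j}$, every $y$ within $j\sqrt{t_j}$ of $y_j$ is the center of a wall of $V(t_j)$.

Blow up at $y_j$ by the factor $t_j^{-1/2}$, and let $N$ be a subsequential limit on $[1,16]$. By Proposition~\ref{edge-proposition} and the choice of $L$, the set $N(1)$ has distance at least $\kappa$ from
\[
   \{z=0\}\cup\{|x|\ge L,\ |z|\le1\}.
\]
That set contains $\{|z|\le f(x,1)\}$. By (F2) and (F5), $N(s)$ is disjoint from $\{|z|\le f(x,s)\}$ for all $s$. Hence, for $4\le s\le16$, it has distance at least $c$ from $\{z=0,\,|x|\le4L\}$. But by construction, that distance is at most $12\kappa<c$ for some such $s$.
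\end{proof}

\begin{lemma}[Hole Lemma]\label{hole-lemma}
After decreasing $t_0$, the following holds. Let $t'>0$, and let $O$ be a weak set flow on $[t',\infty)$ such that $O(t')$ lies within distance $2\kappa\sqrt{t'}$ of $V(t')$. Then
\[
    \dist(O(t),Y(t))\ge\tfrac15\sqrt t\qquad\text{for }2t'\le t\le t_0.
\]
\end{lemma}

\begin{proof}
Consider a sequence of such flows, with times $t_j'\le t_j\to0$, and blow up at points $y_j\in\Gamma$ by the factors $t_j^{-1/2}$. After passing to a subsequence, $t_j'/t_j\to a\in[0,1]$, and the flows converge to a weak set flow on $[a,\infty)$. Its initial slice lies in
\[
  (\overline W\times\RR)\cup\{|z|\le2\kappa\sqrt a\}.
\]
Since $\kappa\le\eps$, the limit is $\eps$-thin by Lemma~\ref{thin-lemma}. This has two consequences, provided $t_0$ is small and $t'\le t\le t_0$.

First, since $\eps<\frac1{10}$, the time-$1$ slice of an $\eps$-thin flow has distance greater than $\frac14$ from the points $(0,\pm\frac12,0)$. Thus the two circles in $Y(t)$ have distance at least $\frac15\sqrt t$ from $O(t)$.

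Second, let $y\in\Gamma$. By Lemma~\ref{expanding-lemma}, applied to limits on $[1,4]$,
\begin{equation}\label{hole-step}
 O(t)\cap B(y,\sqrt t)=\varnothing
 \quad\Longrightarrow\quad
 O(s)\cap B(y,\sqrt s)=\varnothing\ \text{ for }2t\le s\le4t.
\end{equation}
If $y\in K$, then $\dist(y,V(t'))\ge5\sqrt{t'}$, so the hypothesis of \eqref{hole-step} holds at time $t'$. By induction, $O(t)$ is disjoint from $B(y,\sqrt t)$ for all $t\in[2t',t_0]$. That ball contains the $\frac12\sqrt t$-neighborhood of the rung through $y$.
\end{proof}

\section{Constructing the Flows}\label{construction-section}

Fix $K$, and let $t_i=4^{-i}t_0$.

\begin{lemma}\label{smoothing-lemma}
There are smooth, compact regions $D_i$ such that
\[
 \{\dist(\cdot,V(t_i))\le\kappa\sqrt{t_i}\}\ \subset\ D_i\ \subset\ \{\dist(\cdot,V(t_i))\le2\kappa\sqrt{t_i}\},
\]
and such that the area measures of $\partial D_i$ converge to that of $\partial\Omega$.
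\end{lemma}

\begin{proof}
Write $t=t_i$ and $d=\dist(\cdot,V(t))$, and let $A=\{\kappa\sqrt t<d<2\kappa\sqrt t\}$. Fix a small $r>0$. Outside the $r$-neighborhood of $\Gamma$, for large $i$, the set $A$ is the layer of $\Omega$ at depths between $(8-2\kappa)\sqrt t$ and $(8-\kappa)\sqrt t$. Inside that neighborhood, $A$ lies within a fixed multiple of $\sqrt t$ of $\partial\Omega$. Since $\partial\Omega'$ is asymptotically conical at the origin, this part of $A$ has volume $O(r^2\sqrt t+t^{3/2})$. As $r$ is arbitrary,
\[
   \Hh^4(A)\le\kappa\sqrt t\,\bigl(\Hh^3(\partial\Omega)+o(1)\bigr).
\]
Now mollify $d$ at a scale much smaller than $\sqrt t$. By the coarea formula and Sard's theorem, some regular sublevel set $D_i$ satisfies the stated inclusions and has boundary area at most $\Hh^3(\partial\Omega)+o(1)$. Since $D_i\to\Omega$ in $L^1$, lower semicontinuity of perimeter gives convergence of the area measures.
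\end{proof}

Let $O_i$ and $N_i$ be the level set flows that start, at time $t_i$, from $D_i$ and from the closure of its complement. Thus $O_i(t)\cup N_i(t)=\RR^4$. By Lemma~\ref{hole-lemma}, and by repeated use of Lemma~\ref{wall-lemma},
\begin{equation}\label{trapped}
 \dist(N_i(t),V(t))\ge3\kappa\sqrt t,
 \qquad
 \dist(O_i(t),Y(t))\ge\tfrac15\sqrt t
\end{equation}
for $4t_i\le t\le t_0$. In particular, $D_i$ is a positive distance from $N_{i+1}(t_i)$. Hence, by (F2),
\[
   O_i(t)\ \subset\ \RR^4\setminus N_{i+1}(t)\ \subset\ O_{i+1}(t)\qquad(t\ge t_i).
\]
It follows that
\[
   \Uu:=\bigcup_i O_i
\]
is open in $\RR^4\times(0,\infty)$, and that the spacetime boundaries $\partial O_i$ converge to $\partial\Uu$.

Let $\Mm_i$ be the standard flow supported on $\partial O_i$ given by (F4). By (F1), a subsequence converges to a standard flow $\Mm$ on $(0,t_0)$ with support $\partial\Uu$. Note that
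\begin{equation}\label{disjointness}
 \text{the support of each $\Mm_i$ is disjoint from the support of $\Mm$.}
\end{equation}
Also, by \eqref{trapped}, for $0<t<t_0$,
\begin{equation}\label{separation}
 \text{$V(t)$ and $Y(t)$ avoid $M(t)$, and every path joining them meets $M(t)$.}
\end{equation}

Every compact subset of $U(t)$ lies in some $O_i(t)$. Thus Assertion~\eqref{inner-item} of Theorem~\ref{main-theorem} follows from the semigroup property of level set flow.

By Lemma~\ref{smoothing-lemma}, $\Mm$ satisfies Brakke's inequality down to time $0$, with the area measure of $\partial\Omega$ as initial measure. That measure is also the limit of the area measures of $M(t)$ as $t\uparrow0$, because the monotonicity formula prevents area from concentrating on $\Gamma$. Thus the two flows together form an integral Brakke flow, which we still call $\Mm$.

Let $p\in\partial\Omega\setminus\Gamma$. The flow is smooth near $p$ up to time $0$. For small $t>0$, the set $U(t)$ contains $V(t)$ and, by comparison with balls, lies within $O(\sqrt t)$ of $\Omega$. Hence $M(t)$ passes within $O(\sqrt t)$ of $p$, so the flow does not vanish there. By Brakke's regularity theorem \cite{KT,Ton}, it is smooth in a full neighborhood of $(p,0)$. Therefore $\Mm$ is standard, its singular set at time $0$ is $\Gamma$, and its area measure is continuous at time $0$.

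Finally, let $F_r(p,t)$ be the Gaussian integral over $M(-r^2)$ of the backward heat kernel centered at $(p,t)$. As $r\downarrow0$, the continuous functions $F_r(\cdot,0)$ decrease to $\Theta(\cdot,0)$, which is at most the entropy of $S$. By compactness, there is an $r$ such that $F_r(\cdot,0)<2$ on a closed ball containing the flow. By continuity, there is a $\tau\in(0,t_0)$, independent of $K$, such that $F_r(\cdot,t)<2$ on that ball for $0\le t\le\tau$. By monotonicity, $\Theta<2$ up to time $\tau$. This proves Assertion~\eqref{density-item}.

\section{Cones Cannot Persist}\label{cones-section}

In this section and the next, $\Mm$ and $\Mm_i$ are arbitrary flows as in Theorem~\ref{regularity-theorem}. By a {\bf regular minimal cone}, we mean a non-flat, multiplicity-one minimal hypercone in $\RR^4$ that is smooth away from the origin.

\begin{lemma}\label{subsolution-lemma}
Let $J$ be a regular minimal cone. There exist $\delta\in(0,\frac12)$ and a smooth function $\varphi$ on $(J\cap\{\delta\le|p|\le5\})\times[1,4]$ such that:
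\begin{enumerate}
\item $\varphi_t<\Delta\varphi+|A|^2\varphi$.
\item $\varphi<0$ where $|p|=\delta$ and where $|p|=5$.
\item $\varphi(\cdot,1)<1$ everywhere, and $\varphi(\cdot,1)<0$ outside $\{1<|p|<2\}$.
\item $\varphi(\cdot,4)>3$ on $\{2\le|p|\le4\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The link of $J$ is a connected minimal surface in $\Ss^3$ that is not totally geodesic. By Simons \cite{Sim}, it carries a positive function $h$ with $\Delta h+|A|^2h=\mu h$ and $\mu\ge2$. Writing $r=|p|$, the function $r^{-1}w(r,t)h$ solves $\partial_t=\Delta+|A|^2$ on $J$ if
\begin{equation}\label{hardy}
   w_t=w_{rr}+\mu r^{-2}w .
\end{equation}
Fix a nonzero smooth function $w_0\ge0$, compactly supported in $(1,2)$, with $r^{-1}w_0h<1$. Let $w$ solve \eqref{hardy} on $[\delta,5]\times[1,4]$ with initial value $w_0$ and zero boundary values. In what follows, $c$ denotes positive constants independent of $\delta$.

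The function $w$ is a supersolution of the heat equation. After one unit of time, the Dirichlet heat kernel of $[\delta,5]$ is at least $c(r-\delta)(r'-\delta)$ for $r,r'\le4$. Thus $w(r,2)\ge c(r-\delta)$ on $[\delta,4]$.

Since $\mu>\frac14$, there is an $m>1$ such that $\partial_r^2+\mu r^{-2}$ has a positive Dirichlet eigenfunction $g$ on $(1,m)$ with eigenvalue $\gamma>0$. For small $\delta$, we have $w(r,2)\ge c\,\delta\,g(r/\delta)$ on $[\delta,m\delta]$. By the maximum principle,
\[
   w(r,3)\ge c\,\delta\,e^{\gamma/\delta^2}g(r/\delta)\quad\text{on }[\delta,m\delta].
\]
Using the heat kernel once more, we get $w(r,4)\ge c\,\delta^3e^{\gamma/\delta^2}$ on $[2,4]$. This tends to infinity as $\delta\to0$.

Fix $\delta$ so that $r^{-1}wh>4$ at time $4$ for $2\le r\le4$. Let $\varphi=r^{-1}wh-\eta e^{kt}$, where $k$ exceeds the maximum of $|A|^2$ on the domain and $\eta>0$ is small.
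\end{proof}

\begin{proposition}\label{persistence-proposition}
There is no point at which every tangent flow to $\Mm$ is a static regular minimal cone.
\end{proposition}

\begin{proof}
Suppose that the spacetime origin is such a point. Let
\[
   E(\rho)=M(\rho^2)\cap\{\rho\le|p|\le2\rho\}.
\]
For small $\rho$, this set is nonempty and consists of regular points.

\begin{claim}
There exist $c,\rho_0>0$ with the following property. If $\rho\le\rho_0$, and if $N$ is a weak set flow on $[\rho^2,4\rho^2]$ that is disjoint from the support of $\Mm$, then
\[
 \dist(N(\rho^2),E(\rho))\ge c\rho
 \quad\Longrightarrow\quad
 \dist(N(4\rho^2),E(2\rho))\ge2c\rho .
\]
\end{claim}

Suppose not. Then there are counterexamples $N_j$ with $c_j\to0$ and $\rho_j\to0$. Dilate parabolically by $1/\rho_j$, and let $M^j(t)$ be the slices of the dilated flow $\Mm$. After passing to a subsequence, these flows converge to a static regular minimal cone $J$, smoothly away from the vertex. Transfer the function $\varphi$ of Lemma~\ref{subsolution-lemma} to $M^j(t)$ by normal projection, and let
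\[
  Q_j(t)=\{q+u\,\nu(q): q\in M^j(t),\ |u|\le c_j\varphi(q,t)\}.
\]
These sets form a compact subset of spacetime. For large $j$, the set $Q_j(1)$ is disjoint from $N_j(1)$, by property~(3) of $\varphi$.

On each of the graphs $u=\pm c_j\varphi$, the outward velocity minus the outward mean curvature is
\[
   c_j\bigl(\varphi_t-\Delta\varphi-|A|^2\varphi+o(1)\bigr),
\]
which is negative for large $j$. Thus, by (F3), $N_j$ cannot first touch $Q_j$ at a point where $\varphi>0$. It cannot touch $Q_j$ where $\varphi=0$, because such points lie on $M^j(t)$. Hence $N_j(4)$ is disjoint from $Q_j(4)$. By property~(4), $Q_j(4)$ contains the $2c_j$-neighborhood of the dilated set $E(2\rho_j)$. This contradiction proves the claim.

We may assume that $\rho_0$ is small. Apply the claim to the support of $\Mm_i$. That support is closed and does not contain the spacetime origin. Therefore $\dist(M_i(\rho^2),E(\rho))\ge c\rho$ for $\rho=2^{-k}\rho_0$ once $k$ is large. By induction,
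\[
   \dist(M_i(\rho_0^2),E(\rho_0))\ge c\rho_0
\]
for every $i$. But $\Mm_i$ converges smoothly to $\Mm$ near the points of $E(\rho_0)$.
\end{proof}

\section{Almost Every Time Is Regular}\label{regular-section}

For a subset $Z$ of spacetime, let $\|Z\|$ be the outer Lebesgue measure of its projection to the time axis. A {\bf horizontal} line is a line in a time slice, and a {\bf vertical} line is a line parallel to the time axis. We call a point {\bf cylindrical} if some tangent flow there is a multiplicity-one shrinking $\Ss^1\times\RR^2$.

\begin{lemma}\label{spine-lemma}
Let $X$ be a singular point with $\Theta(X)<2$ that is not cylindrical, and let $\Nn$ be a tangent flow at $X$. Then either the spine of $\Nn$ lies in a horizontal line, or it lies in the time axis and $\Nn$ is a regular minimal cone for $t<0$.
\end{lemma}

\begin{proof}
All densities of $\Nn$ are less than $2$, and $\Nn$ is not planar. A stationary one-dimensional integral varifold in a surface that is cyclic mod $2$ has an even number of edges at each vertex. Thus it is a smooth, embedded curve if its densities are less than $2$.

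Let $E$ be as in (F6). If $\dim E\ge2$, then $\Nn$ is, for $t<0$, the product of $\RR^2$ and a smooth, embedded shrinking curve. The curve is a line or a circle \cite{AL}, and both are excluded. Hence $\dim E\le1$.

If the spine is not $E\times\{0\}$, then $\Nn$ is a stationary cone for $t<0$. Consider a stationary cone in $\RR^4$ that splits off a line, is cyclic mod $2$, and has density less than $2$. The link of its two-dimensional factor is a smooth, embedded geodesic, so the cone is a hyperplane. Applied to $\Nn$, this gives $E=\{0\}$. Applied to the tangent cones of $\Nn$ away from the vertex, together with Allard's theorem, it shows that $\Nn$ is a regular minimal cone.
\end{proof}

\begin{lemma}\label{cylinder-lemma}
If $Z$ is the set of cylindrical points, then $\|Z\|=0$.
\end{lemma}

\begin{proof}
By (F7), each $X=(p,t)\in Z$ has a well-defined axis $\Pi_X$, which is a $2$-plane. Let $Z(\eta,r)$ be the set of $X\in Z$ such that, for all $\rho\le r$, the hypersurface $\rho^{-1}(M(t-\rho^2)-p)$ is $\eta$-close in $C^2$, in $B(0,1/\eta)$, to the cylinder of radius $\sqrt2$ about $\Pi_X$. For each $\eta$, these sets increase to $Z$ as $r\downarrow0$.

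Let $X,X'\in Z(\eta,r)$, and suppose that $d:=\max\{|p-p'|,|t-t'|^{1/2}\}\le r/3$. Near $p$, the slice $M(t-4d^2)$ is close to a cylinder of radius $(8d^2)^{1/2}$ about $p+\Pi_X$. It is also close to a cylinder of radius $(8d^2+2(t'-t))^{1/2}$ about $p'+\Pi_{X'}$. Therefore
\begin{equation}\label{flatness}
   |t-t'|\le\delta(\eta)\,d^2,\qquad \dist(p',p+\Pi_X)\le\delta(\eta)\,d,
\end{equation}
where $\delta(\eta)\to0$ as $\eta\to0$.

Fix a small $\eta_0$. We can write $Z$ as a countable union of sets $Z_1$, each lying in some $Z(\eta_0,r_0)$, having parabolic diameter at most $r_0/3$, and having all its axes within $\eta_0$ of a fixed plane $\Pi$. By \eqref{flatness}, $d\le2|\pi(p-p')|$ on $Z_1$, where $\pi$ is the orthogonal projection to $\Pi$.

For small $s$, cover $\pi(Z_1)$ by at most $C_1s^{-2}$ squares of side $s$, where $C_1$ depends only on $Z_1$. If $s\le r/10$, then the points of $Z_1\cap Z(\eta,r)$ over any one square have times in an interval of length $8\delta(\eta)s^2$. Thus
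\[
   \|Z_1\cap Z(\eta,r)\|\le8C_1\delta(\eta).
\]
Let $r\to0$, and then let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{regularity-theorem}]
By Lemma~\ref{cylinder-lemma}, it suffices to consider the non-cylindrical singular points $X$ with $\Theta(X)<2$. By Lemma~\ref{spine-lemma} and upper semicontinuity of density, for each such $X$ there is a $\delta>0$ with the following property. For every $r\le\delta$, the points of $P(X,r)$ of density at least $\Theta(X)-\delta$ all lie within parabolic distance $r/16$ of a single horizontal or vertical line through $X$.

Sort the points according to a rational value of $\delta$ and an interval of length $\delta$ containing $\Theta(X)$. This gives countably many sets $Z$ such that, for $X\in Z$ and $r\le\delta$, the set $Z\cap P(X,r)$ lies within $r/16$ of such a line. We say that $X$ is {\bf vertical at scale $r$} if the line can be taken to be vertical. Suppose, for a contradiction, that $\|Z\|>0$ for one of these sets.

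Let $r_k=4^{-k}$. A {\bf $k$-cell} is a subset of $Z$ that has spatial diameter at most $r_k$ and whose times lie in an interval of length $r_k^2$. Note that a $k$-cell lies in $P(X,r_k)$ for each of its points $X$. Start with a $k_0$-cell $Z_0$ such that $r_{k_0}\le\delta$ and $\|Z_0\|>0$, and subdivide it repeatedly as follows.
\begin{itemize}
\item If every point of a $k$-cell is vertical at scale $r_k$, then its spatial diameter is at most $r_k/8$. We cut it, according to time, into at most $16$ cells of the next generation.
\item Otherwise, we call the cell {\bf flat}. It lies within $r_k/16$ of a horizontal line. We cut it, along that line, into at most $8$ cells of the next generation.
\end{itemize}
Give each $k$-cell the weight $r_k^2$. Subdivision never increases total weight, and it at least halves the weight of a flat cell. Thus the set of points that belong to $j$ or more flat cells satisfies $\|\cdot\|\le2^{-j}r_{k_0}^2$.

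Consequently, there is a subset $Z'$ of some $k_1$-cell such that $\|Z'\|>0$ and such that each point of $Z'$ is vertical at every scale $r_k$ with $k\ge k_1$. Let $X=(p,t)$ and $X'=(p',t')$ be in $Z'$. If $k\ge k_1$, $X'\in P(X,r_k)$, and $|t-t'|\le r_{k+1}^2$, then $X'\in P(X,r_{k+1})$. By induction,
\begin{equation}\label{graph}
   |p-p'|\le4\,|t-t'|^{1/2}.
\end{equation}

By the Lebesgue density theorem, there is an $X\in Z'$ such that, for every rational $c<\Theta(X)$, the times of $Z'\cap\{\Theta>c\}$ have outer density one at the time of $X$. By \eqref{graph} and upper semicontinuity, the spine of every tangent flow at $X$ meets every time slice. By (F6) and Lemma~\ref{spine-lemma}, every tangent flow at $X$ is a static regular minimal cone. This contradicts Proposition~\ref{persistence-proposition}.
\end{proof}

\section{Counting Handles}\label{counting-section}

\begin{proof}[Completion of the proof of Theorem~\ref{main-theorem}]
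By \eqref{disjointness}, Theorem~\ref{regularity-theorem} applies on $(a,\tau)$ for each $a>0$. Since $\Theta<2$, this gives Assertion~\eqref{regular-item}.

Let $t\in(0,\tau]$ be a regular time, and suppose that $n=n_K(t)\ge2$. Let $y_1,\dots,y_n$ be the midpoints, in cyclic order, of the components of $\Gamma\setminus K$ of length at least $2\Lambda\sqrt t$. Let $I_j$ be the arc from $y_j$ to $y_{j+1}$, with indices mod $n$, and choose $k_j\in K\cap I_j$. Consider the three-dimensional balls
\[
   B_j=\Phi(\{|x|\le L\sqrt t,\ z=0,\ y\in I_j\}).
\]
The two ends of $\partial B_j$ are walls. By the choice of $L$, after decreasing $\tau$ if necessary, the rest of $\partial B_j$ lies in $\Omega$ at distance at least $8\sqrt t$ from $\partial\Omega$. Hence $\partial B_j\subset V(t)$.

For $j<n$, let $\gamma_j$ be a loop in $Y(t)$ that goes up the rung through $k_j$, along the upper circle, down the rung through $k_n$, and back along the lower circle. It crosses $B_j$ once and $B_n$ once, transversely, and it misses the other balls. Thus, for $j,l<n$, the linking number of $\gamma_j$ and $\partial B_l$ is $\pm\delta_{jl}$. It follows that $\gamma_1,\dots,\gamma_{n-1}$ are linearly independent in $H_1(\RR^4\setminus V(t);\RR)$.

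By \eqref{separation}, the component of $\RR^4\setminus M(t)$ that contains $Y(t)$ is disjoint from $V(t)$. The loops are therefore independent in that component. By Poincar\'e and Alexander duality,
\[
   b_1(M(t))=b_2(M(t))=b_1(\RR^4\setminus M(t))\ge n-1.
\]
This proves Assertion~\eqref{betti-item}.

Finally, let $y\in\Gamma$. If $y\in K$, then, for all small $t$, the segment from $\Phi(0,0,y)$ to $\Phi(0,\frac12\sqrt t,y)$ avoids $M(t)$. If $y\notin K$, then, for all small $t$, it meets $M(t)$, by \eqref{separation}. Thus the flow determines $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro-theorem}]
Let $K$ consist of a monotone sequence and its limit, chosen so that the components of $\Gamma\setminus K$ have lengths proportional to $1/(j\log^2j)$ for $j\ge2$. For small $t$, the number $n_K(t)$ is at least a constant times $t^{-1/2}|\log t|^{-2}$. The four assertions now follow from Theorem~\ref{main-theorem}.

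The diffeomorphism type of $M(t)$ is constant on any interval of regular times. Since $b_1(M(t))$ tends to infinity as $t\downarrow0$ through regular times, there are singular times arbitrarily close to $0$ from above. Any two singular times are separated by a regular time, so the singular set has infinitely many components.
\end{proof}

\appendix

\section{A Circle of Conical Singularities}

Here we prove Proposition~\ref{edge-proposition}. As in \cite{LZ,CLSZ}, we adjust finitely many modes of the initial surface by a topological argument.

Write $\xi=(x,z)$. A family of hypersurfaces $\Phi(\Sigma(t)\times\RR/2\pi R\ZZ)$ moves by mean curvature if and only if the surfaces $\Sigma(t)\subset\RR^3$ move with velocity
\begin{equation}\label{profile-flow}
    H-\frac{(\mathbf e_3\cdot\nu)\,\nu}{R+z}.
\end{equation}
Let $S_t=|t|^{1/2}S$, with $S_0=C$, and let $\sigma(\xi,t)=(|\xi|^2+|t|)^{1/2}$. The flow $S_t$ has bounded geometry at scale $\sigma$, up to time $0$.

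The operator $\Delta-\frac12\xi\cdot\nabla+|A|^2+\frac12$ on $S$ has an orthonormal basis of eigenfunctions $\phi_j$ in the Gaussian $L^2$ space, with eigenvalues $-\lambda_j$, where $\lambda_j\to\infty$; see \cite[Section~2]{LZ}. Choose $\alpha\in(0,1)$ so that $\alpha/2$ is not one of the $\lambda_j$. We call $\phi_1,\dots,\phi_m$ the {\bf low modes}, where $\lambda_j<\alpha/2$ exactly when $j\le m$. Choose smooth, compactly supported functions $\psi_1,\dots,\psi_m$ on $S$ with $\langle\psi_i,\phi_j\rangle=\delta_{ij}$ for $j\le m$.

Fix a compact, embedded surface in $B(0,5)$ that is smooth except at the origin and that bounds a region equal to $W$ in $B(0,4)$. Let $R$ be large, and set
\[
   \rho=R^{-1},\qquad\beta=R^{-1/2}.
\]
For small $b\in\RR^m$, we define a smooth, closed, connected surface at time $-\rho^2$ as follows. In $B(0,3)$, it is the normal graph of $\rho\sum b_i\psi_i(\xi/\rho)$ over $\rho S$. It is joined to the fixed surface by a cutoff in $B(0,4)\setminus B(0,3)$. We let it evolve by \eqref{profile-flow}.

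By pseudolocality \cite[Theorem~1.5]{INS} and interior estimates, applied in $\RR^4$, the following holds for as long as the flow is smooth and $t<0$. Outside $B(0,\frac12)$, the surface stays within $O(\rho^2)$ of the fixed surface in every $C^k$ norm.

Let $t_*\in[-\rho^2,0)$. Suppose that the flow is smooth on $[-\rho^2,t_*]$, and that its inner part is the normal graph of a function $u$ over $S_t\cap\{|\xi|\le2\}$. At each $(\xi,t)$, take the parabolic $C^{2,1/2}$ norm of $u$ on a neighborhood of size $\sigma/10$ rescaled to unit size, and divide it by $\sigma^{1+\alpha}$. Let $\|u\|_*$ be the supremum of these numbers. We call $(b,t_*)$ {\bf admissible} if $\|u\|_*\le\beta$. In that case, let $\mathcal P(b,t_*)\in\RR^m$ be the vector of low modes of the function
\[
   \xi\mapsto|t_*|^{-1/2}u(|t_*|^{1/2}\xi,t_*),
\]
truncated to $|\xi|\le|t_*|^{-1/2}$.

\begin{claim}
If $R$ is sufficiently large, if $(b,t_*)$ is admissible, and if $\mathcal P(b,t_*)=0$, then $\|u\|_*\le\beta/2$.
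\end{claim}

\begin{proof}
Consider a sequence of such flows with $R\to\infty$, and let $v=u/\beta$. The nonlinear terms and the second term of \eqref{profile-flow} give
\[
   v_t=\Delta v+|A|^2v+O(\beta\sigma^{\alpha-1}),
\]
where the time derivative is in the normal direction and the error bound holds in the scale-invariant $C^{1/2}$ norm. Where $|\xi|\ge1$, pseudolocality and the Schauder estimates show that the norm of $u$ is $O(1/R)=o(\beta)$. The initial values lie in a fixed finite-dimensional space after scaling. Thus, by the Schauder estimates, it suffices to show that $\sup|v|/\sigma^{1+\alpha}\to0$.

Suppose instead that $|v|\ge c\,\sigma^{1+\alpha}$ at a sequence of points, where $c>0$. Let $\sigma_R$ be the value of $\sigma$ at those points. If $\rho/\sigma_R\to0$ along a subsequence, then the points lie far outside the support of the initial value. Since $|v_t|=O(\sigma^{\alpha-1})$, we would get $|v|=O(\rho^2\sigma_R^{\alpha-1})=o(\sigma_R^{1+\alpha})$. Hence $\sigma_R=O(\rho)$.

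Dilate parabolically by $1/\sigma_R$, and divide $v$ by $\sigma_R^{1+\alpha}$. A subsequence converges to a solution $v$ of $v_t=\Delta v+|A|^2v$ on $S_t$, for $t$ between some $t_-\in[-\infty,0)$ and some $t_+\in[-1,0]$. The limit satisfies $|v|\le\sigma^{1+\alpha}$, with the corresponding derivative bounds, and it is nonzero at some point where $\sigma=1$.

For $t<0$, the $\phi_j$-coefficient of $|t|^{-1/2}v(|t|^{1/2}\xi,t)$ has the form $c_j|t|^{\lambda_j}$, and it is $O(|t|^{\alpha/2})$. The low modes vanish: by this bound if $t_+=0$, and because $\mathcal P=0$ if $t_+<0$. If $t_-=-\infty$, then the same bound shows that the other modes vanish. If $t_-$ is finite, then the rescaled initial value is a combination of the $\psi_i$ with no low modes, so it is zero. In either case, $v=0$ for $t<0$. By continuity, $v$ also vanishes at time $0$ away from the origin, if it is defined there. This is a contradiction.
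\end{proof}

Fix such an $R$. The set of pairs $(b,t_*)$ with $\|u\|_*<\beta$ is relatively open in $\RR^m\times[-\rho^2,0)$. By the claim, the zero set of $\mathcal P$ in it is compact over each compact interval of times. Since $\mathcal P(b,-\rho^2)=b$, the map $\mathcal P(\cdot,t_*)$ has degree one for every $t_*<0$, and so it has a zero.

Letting $t_*\uparrow0$ and passing to a subsequence, we get a $b$ that is admissible for all $t_*<0$. The corresponding flow converges smoothly away from the origin, as $t\uparrow0$, to the boundary of a region $\Omega'$. At scale $\sigma$, it differs from $S_t$ by a relative error $O(\sigma^\alpha)$, up to and including time $0$. All the assertions of Proposition~\ref{edge-proposition} follow, with $T=\rho^2$.

\end{document}
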